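\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[A spectral gap in rank one]{An essential spectral gap for homogeneous vector bundles on all convex cocompact spaces of real rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
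\subjclass[2020]{Primary: 58J50; secondary: 22E40, 43A85, 42B10}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove that every convex cocompact locally symmetric space of real rank one and infinite volume has an essential spectral gap. No condition is imposed on the limit set, and the quaternionic and octonionic cases are included. The width of the gap is the same for all homogeneous vector bundles, all unitary twists and all finite covers.
\end{abstract}

\section*{Introduction}

On a manifold of infinite volume, the poles of the continued resolvent of the Laplacian take over the role of eigenvalues. Their distance from the continuous spectrum limits the rate at which waves decay. For a symmetric space $X=G/K$ of real rank one they are known explicitly, by Hilgert and Pasquale \cite{HP} for functions and by Roby \cite{Roby} for all homogeneous vector bundles. In particular, they keep away from the spectrum at high frequency. A quotient $\Gamma\backslash X$ has trapped geodesics, and there is no longer a formula. A basic question is whether a strip free of high-frequency resonances survives. Such a strip is called an \emph{essential spectral gap}. Zworski \cite{Zw} conjectured that hyperbolic trapping always leaves one.

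Let $\Gamma$ be convex cocompact. If its critical exponent is less than half the volume entropy of $X$, a gap follows from the convergence of Poincar\'e series. Without this condition, Bourgain and Dyatlov \cite{BD} obtained a gap for all hyperbolic surfaces, through the fractal uncertainty principle of Dyatlov and Zahl \cite{DZ}. Using Cohen's higher-dimensional principle \cite{Co}, Tao \cite[Theorem A.1]{Tao} treated real hyperbolic manifolds whose limit set contains no circle. Cunningham \cite{Cu} treated complex hyperbolic manifolds whose limit set contains no complex circle, and left the other ones as an open question. These results concern functions. We know of no comparable result for the last two rows of the following table, where $p$ and $q$ are the multiplicities of the short and the long restricted root.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$G$ & $X$ & $p$ & $q$\\ \hline
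$\mathrm{Spin}(n,1)$ & real hyperbolic space & $0$ & $n-1$\\
$\mathrm{SU}(n,1)$ & complex hyperbolic space & $2n-2$ & $1$\\
$\mathrm{Sp}(n,1)$ & quaternionic hyperbolic space & $4n-4$ & $3$\\
$\mathrm F_4$ & octonionic hyperbolic plane & $8$ & $7$\\ \hline
\end{tabular}
\end{center}

We settle the question in all four cases and for all bundles. As in \cite{Roby}, resonances come in families indexed by $\sigma\in\hat M$, where $MAN$ is a minimal parabolic subgroup. Let $\varphi$ be a finite-dimensional unitary representation of $\Gamma$. Following Bunke and Olbrich \cite{BO}, we call $\lambda\in\mathbb C$ a \emph{resonance of type $(\sigma,\varphi)$} if the principal series with parameter $(\sigma,\lambda)$, twisted by $\varphi$, has a nonzero $\Gamma$-invariant distribution supported on the limit set. The continuous spectrum corresponds to $\Re\lambda=0$.

\begin{Thm}\label{T1}
Let $G$ be a connected linear simple Lie group of real rank one, and let $\Gamma\subset G$ be torsion-free, convex cocompact and not cocompact. There is $\beta=\beta(\Gamma)>0$ with the following property. For each $\sigma\in\hat M$ there is $C_\sigma$ such that, for every $\varphi$, the region
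\[
|\Re\lambda|<\beta,\qquad |\Im\lambda|>C_\sigma
\]
contains no resonance of type $(\sigma,\varphi)$.
\end{Thm}

\begin{Thm}\label{T2}
Suppose in addition that $X$ is not the octonionic plane. Let $E_\tau$ be any homogeneous vector bundle, and let $\Delta$ be the negative of the Casimir operator on $\Gamma\backslash E_\tau$. On smooth compactly supported sections, $(\Delta-z)^{-1}$ continues holomorphically from $\Im z>0$ to a region $\{\Re z>C_\tau,\ |\Im z|<\beta\sqrt{\Re z}\}$.
\end{Thm}

The octonionic plane is left out of Theorem \ref{T2} only because the spectral decomposition of \cite{BO} is not available for all its quotients. Taking for $\varphi$ a permutation representation in Theorem \ref{T1} gives:

\begin{Cor}
The constants $\beta$ and $C_\sigma$ of $\Gamma$ serve for all subgroups of finite index in $\Gamma$.
\end{Cor}

The proof is by contradiction. It gives neither a value of $\beta$ nor a resolvent bound.

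Here is the plan. The obstacle to the earlier methods is that the convex core may contain closed totally geodesic submanifolds, near which a geodesic can make long stays. Section \ref{S1} describes their geometry. Sections \ref{S2} and \ref{S3} show that a failure of the gap produces one itinerary of stays along which a wave loses almost no mass. Section \ref{S4} bounds the length of these stays. Section \ref{S5} applies uncertainty principles in the direction of the centre of $N$, an idea taken from \cite{ADM,Cu}. This ends the proof in the real case. In the other cases it forces the itinerary to be essentially periodic, with period the Ehrenfest time of the centre. Section \ref{S6} excludes such itineraries. For them a volume bound in the centre loses nothing, and the remaining variables lie on round spheres, where the restriction estimate of Du and Zhang \cite{DuZ} gives a gain. The Euclidean estimates are proved in Appendix \ref{App}.

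\section{General notation}\label{S1}

\underline{Context}: We scale $X$ so that the long root is $2$, and put $o=eK$, $D=p+q$ and $Q=p+2q$. The limit set is $\Lambda$, and ``the hull'' is its convex hull.

\underline{The boundary}: The group $N=\mathfrak v\oplus\mathfrak z=\R^p\oplus\R^q$ has product $(v,z)(v',z')=(v+v',z+z'+\frac12[v,v'])$, dilations $\delta_r(v,z)=(rv,r^2z)$ and gauge $(|v|^4/16+|z|^2)^{1/4}$. The maps $J_z$ defined by $\langle J_zv,v'\rangle=\langle z,[v,v']\rangle$ satisfy $|J_zv|=|z||v|$. The $K$-invariant gauge distance $d$ on $\partial X$ satisfies $d(gx,gy)^2=|g'(x)||g'(y)|d(x,y)^2$. Distances refer to the gauge unless they are called Euclidean.

A \emph{chart} identifies the complement of a point $\infty\in\partial X$ with $N$. Our charts come from a compact set of isometries. The sets $\{v=\mathrm{const}\}\cup\{\infty\}$ are called \emph{chains}, and the straight lines in them are \emph{vertical}. Chains and vertical lines bound totally geodesic subspaces of curvature $-4$.

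If $d(x_0,y_0)\gtrsim1$, the \emph{paired charts} at $(x_0,y_0)$ are a chart for $x$ with $(x_0,y_0)=(0,\infty)$ and its image under the geodesic inversion, used for $y$. Let $P^{1/4}$ be the cross-ratio $d(x,y)d(x_0,y_0)/d(x,y_0)d(x_0,y)$. The inversion sends $(v,0)$ to $(-4v/|v|^2,0)$ and $(0,z)$ to $(0,-z/|z|^2)$. It follows that the smooth symmetric function $P$ satisfies
\begin{equation}\label{P}
P(x,y)=1+x\cdot y+O(|x|^2|y|^2),\qquad (v,z)\cdot(v',z'):=\langle v,v'\rangle+2\langle z,z'\rangle ,
\end{equation}
with Euclidean norms.

\underline{Principal series}: The group $\Gamma$ acts on smooth sections over $\partial X$ by
\[
\pi_\lambda(\gamma^{-1})f(x)=|\gamma'(x)|^{Q/2+\lambda}c(\gamma,x)f(\gamma x),
\]
where $c$ is the unitary cocycle given by $\sigma$ and $\varphi$. A \emph{resonant state} is a nonzero invariant functional $u$ supported in $\Lambda$. We embed the bundle in a trivial one and treat $f$ as vector-valued.

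\underline{Sheets}: Lee and Oh \cite{LO} proved that the convex core of $\Gamma\backslash X$ contains only finitely many maximal totally geodesic submanifolds of dimension at least two, and that these are properly immersed. Let $\mathcal S$ be the set of their lifts. A unit ball of $X$ meets $O(1)$ of them. We call $\partial S$, for $S\in\mathcal S$, a \emph{sheet}. It is \emph{full} if it contains a chain, and \emph{thin} otherwise. If $p=0$, all sheets are thin.

By the classification of totally geodesic subspaces \cite{Wolf}, a full sheet bounds a complex, quaternionic or octonionic subspace, according to $X$. If it misses $\infty$, it lies in a translate of $\Sigma_R=\{|v|=R,\ z=0\}$, with $R$ comparable to its diameter. For $r\le R$, the $r$-neighbourhood of $(v_0,z_0)\Sigma_R$ satisfies
\begin{equation}\label{full}
\big||v-v_0|-R\big|\lesssim r,\qquad \big|z-z_0-\tfrac12[v_0,v]\big|\lesssim Rr .
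\end{equation}

\underline{Stays}: A \emph{stay} of a geodesic $c$ is an interval $\{t:\dist(c(t),S)\le1\}$ with $S\in\mathcal S$. It is full or thin according to $S$. Each time lies in $O(1)$ stays. Moving $c$ by a bounded distance moves the ends of a long stay by $O(1)$. On the geodesic from $\infty$ to $x\in N$, time $t$ corresponds to radius $e^{-t}$. Thus the sheet of a stay $[a,b]$ has diameter $\asymp e^{-a}$ and passes within $O(e^{-b})$ of $x$. A ball of radius $r$ meets $O(1)$ sheets of diameter $\gtrsim r$.

\begin{Lemma}\label{holes}
For each $L$ there is $\nu>0$ with the following properties. Let $c$ go from $\infty$ to $x$, and remain in a fixed neighbourhood of the hull during $[t-1/\nu,t+1/\nu]$.
\begin{enumerate}
\item[(a)] If no stay contains $[t-L,t+L]$, every vertical line through $x$ contains a point $x(0,z)$, with $|z|\le e^{-2t}/\nu$, at distance at least $\nu e^{-t}$ from $\Lambda$.
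\item[(b)] Some point $x(0,z)$, with $|z|\le e^{-2t}$, is at distance at least $\nu e^{-t}$ from all thin sheets of diameter $\gtrsim e^{-t}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Otherwise let $\nu\to0$, move $c(t)$ into a compact set by $\Gamma$, and pass to a limit. In (a), a whole vertical line lies in $\Lambda$. The plane it bounds lies in the hull, hence in some $S\in\mathcal S$, and it contains the limit geodesic. This contradicts the hypothesis. In (b), finitely many thin sheets cover a ball in a chain. But each meets the chain in a subsphere of positive codimension.
\end{proof}

\begin{Lemma}\label{thin}
There is $0<\kappa\le1$ such that, for a thin sheet of diameter $\asymp1$ in a chart, the set $\{z:\dist((0,z),\partial S)\le r\}$ lies within $O(r^\kappa)$ of the union of two hyperspheres of $\R^q$ with radii $\asymp1$.
\end{Lemma}
\begin{proof}
For $r=0$ the set is a bounded round sphere, a point, or empty. The claim is then clear if $q=1$ or if its codimension is at least two. If it is a hypersphere and $q\ge2$, then by \cite{Wolf} it is all of $\partial S$, so its radius is $\asymp1$. The sheets in question form a compact semialgebraic family. Hence the smallest thickness that works for all of them tends to $0$ with $r$. It is a semialgebraic function of $r$, so it is $O(r^\kappa)$.
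\end{proof}

\section{Transfer operators and the Knapp--Stein operator}\label{S2}

Suppose that Theorem \ref{T1} fails. After complex conjugation if necessary, there is a sequence of resonant states $u$ with
\[
\Im\lambda=1/h,\qquad h\to0,\qquad \Re\lambda\to0 .
\]
The types $(\sigma,\varphi)$ may vary. We can take $h$ so small in terms of $\sigma$ that every constant depending on $\sigma$ is $h^{-o(1)}$. No constant depends on $\varphi$. Put
\[
T=\tfrac12\log(1/h).
\]
We pass to subsequences freely. We write $a\la b$ for $a\le h^{-o(1)}b$, and call $O(h^\infty)$ \emph{negligible}. A sequence $f$ is \emph{slow} if $\|f\|_{H^m}\la h^{-m}$ for all $m\ge0$. By interpolation it suffices to have $\|f\|_2\la1$ and $\|f\|_{H^m}\la h^{-C-m}$ with $C$ independent of $m$.

Let $\pi^\pm(g^{-1})f=|g'|^{Q/2\pm i/h}f\circ g$. The scalar Knapp--Stein operator $J$, with kernel $c_h\,d(x,y)^{-Q+2i/h}$, is unitary and satisfies $J\pi^+=\pi^-J$ \cite{KS}. Here $|c_h|^2$ is a constant multiple of the spherical Plancherel density, so $|c_h|\asymp h^{-D/2}$. We apply $J$ componentwise.

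\begin{Lemma}\label{diag}
If $f$ is slow and $\e>0$, the part of $Jf(y)$ obtained by a smooth cutoff to $d(x,y)\lesssim h^\e$ is negligible.
\end{Lemma}
\begin{proof}
In a chart centred at $y$, this part is the integral of the gauge to the power $-Q+2i/h$ against a function $g$. Integrate by parts with $v\partial_v+2z\partial_z$. Each step gives a factor $h$, while on $\supp g$ this field costs only $h^{\e-1-o(1)}$. After one step the integral converges absolutely.
\end{proof}

Let $|\gamma|=\dist(o,\gamma o)$, and let $\gamma^\pm$ be the end of the ray from $o$ through $\gamma^{\pm1}o$. In suitable charts, with $\gamma^-=\infty$ in the source and $\gamma^+=0$ in the target, $\gamma$ is the dilation by $e^{-|\gamma|}$.

Given $\ell$, the \emph{letters} are the $\gamma\in\Gamma$ with $|\gamma|=\ell+O(1)$. The balls $B(\gamma^+,Ce^{-\ell})$ cover $\Lambda$ with bounded overlap. Choose a subordinate partition of unity $\psi_\gamma$ near $\Lambda$, with $\psi_\gamma\circ\gamma$ bounded in $C^\infty$. Put
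\[
\cL_\gamma f=\pi_\lambda(\gamma^{-1})(\psi_\gamma f),\qquad \cL=\sum_\gamma\cL_\gamma .
\]
Then $u(\cL f)=u(f)$. For a word $w=(\gamma_1,\dots,\gamma_n)$ put $\gamma_w=\gamma_1\cdots\gamma_n$ and $\cL_w=\cL_{\gamma_n}\cdots\cL_{\gamma_1}$. We only consider words with $d(\gamma_j^-,\gamma_{j+1}^+)\gtrsim1$, since otherwise $\cL_w=0$. For these, the segment $[o,\gamma_wo]$ passes within $O(1)$ of each \emph{junction} $\gamma_1\cdots\gamma_jo$.

We always take $n\le\log T$ and $n\ell=O(T)$. Then $\cL_w=a_w\,\pi^+(\gamma_w^{-1})$, where the matrix $a_w$ is supported at distance $\gtrsim1$ from $\gamma_w^-$ and has all derivatives $\la1$. A ball of radius $e^{-n\ell}$ contains $\gamma_w^\pm$ for $\la1$ words.

\begin{Lemma}\label{basic}
Let $W=W_1\times\dots\times W_n$ be a product of sets of letters, $\cL_W=\sum_{w\in W}\cL_w$, and $f$ slow.
\begin{enumerate}
\item[(a)] $\cL_Wf$ is slow, and $\|\cL_Wf\|\la\|f\|+O(h^\infty)$.
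\item[(b)] If $n\ell\ge3T$ and $\e>0$, then $J\cL_Wf$ is negligible outside the Euclidean $h^{1-\e}$-neighbourhood of $\{\gamma_w^-:w\in W\}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) The crude Sobolev bounds are immediate, so we only need the $L^2$ bound. By composition we may assume $n\ell\le T/2$. If $e^{-n\ell}\ge h^{2\e}$, there are at most $h^{-C\e}$ words. Otherwise $g_w=(a_w\circ\gamma_w^{-1})f$ is slow and supported in $B(\gamma_w^+,Ce^{-|\gamma_w|})$. By Lemma \ref{diag}, $Jg_w$ is negligible on $B(\gamma_w^+,h^\e)$. Thus $J\cL_wf=\pi^-(\gamma_w^{-1})Jg_w$ is negligible outside $B(\gamma_w^-,Ch^{-\e}e^{-|\gamma_w|})$. Both families of balls have overlap at most $h^{-C\e}$, and $\e$ is arbitrary.

(b) Remove the region $d(x,y)\lesssim h^{\e'}$, with $\e'\ll\e$, by Lemma \ref{diag}. What remains of $J\cL_wf(y)$ has phase $\frac2h\log\big(d(x,y)/d(x,\gamma_w^-)\big)$. Each derivative of the amplitude costs at most $h^{-C\e'}$, since $\gamma_w$ contracts by a factor less than $h$. By \eqref{P}, applied at $(x,\gamma_w^-)$, the gradient of the phase is $\gtrsim|y-\gamma_w^-|/h$. Integrate by parts.
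\end{proof}

\begin{Lemma}\label{persist}
Fix $H$. There are $n\to\infty$, as slowly as we wish, and a slow $f$ such that $\|\cL^nf\|\ga1$ for $\ell=HT/n$.
\end{Lemma}
\begin{proof}
Write $\cL^{(j)}$ for $\cL$ with $\ell=j$. Let $f=\sum f_j$ be a Littlewood--Paley decomposition, with $f_j$ at frequency $e^j$. Uniformly in $j$,
\[
\|\cL^{(j)}f_j\|_{C^m}\la h^{-m}e^{Qj}\|f_j\|_\infty .
\]
Since $u(f_j)=u(\cL^{(j)}f_j)$, the order of $u$ is at most $m_0=Q+1$. Give $u$ norm one on $C^{m_0}$, and take $f$ in the unit ball with $|u(f)|\ge1/2$. Then $|u(f_j)|\la h^{-m_0}e^{-j}$, so $|u(f_j)|\ge h$ for some $j=O(T)$. For $g=\cL^{(j)}f_j$ and a suitable $C$, the function $h^Cg$ is slow and $|u(g)|\ge h$.

Fix $n$ and put $g_k=\cL^{kn}g$. Each $h^Cg_k$ is slow, and $\|g_k\|_{C^{m_0}}\ge h$. By interpolation, $h^{C'}\le\|g_k\|\le h^{-C'}$ for small $h$, with $C'$ independent of $k$. So $\|g_{k+1}\|\ge h^{1/n}\|g_k\|$ for some $k\le 2C'n$, and $g_k/\|g_k\|$ is slow. Now let $n\to\infty$ by a diagonal argument.
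\end{proof}

\section{Itineraries}\label{S3}

\begin{Prop}\label{itin}
Fix $H$. There are a product set $W$ with $\|\cL_Wf\|\ga1$, and a family $\mathcal I$ of $o(T)$ intervals labelled full or thin, such that the following holds for all $w\in W$.
\begin{enumerate}
\item[(a)] Each $I\in\mathcal I$ is a stay of $[o,\gamma_wo]$ with the same label, up to $O(1)$ at its ends. If $I$ contains a junction, its sheet as seen from that junction does not depend on $w$.
\item[(b)] For each $\e>0$ there is $L$, independent of $h$ and $w$, such that for small $h$ the other stays of length at least $L$ have total length at most $\e T$.
\end{enumerate}
\end{Prop}
\begin{proof}
We sort the letters into $e^{o(\ell)}$ classes, expand $\cL^n$ and keep the largest term. We do this twice.

First record $|\gamma|$ and $\gamma^\pm$ to within $1/T$. This fixes the times of the junctions up to $O(1)$. For each of the finitely many $S\in\mathcal S$ near $o$, record to within $1$ how long $[o,\gamma^{\pm1}o]$ remains near $S$. Record also which of these subspaces, if any, equals $\gamma^{-1}S$. This fixes the stays through junctions. Finally record the integer part $m_k$ of the total length of the stays of $[o,\gamma o]$ with length in $[2^k,2^{k+1})$. There are $e^{O(\log^2T)}$ classes.

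Sum $m_k$ over the $n$ chosen classes and divide by $T$. Along a subsequence this converges to some $\mu_k$, and $\sum\mu_k<\infty$. So if $L_1\to\infty$ slowly enough, (b) holds for the stays shorter than $L_1$.

Now record the labels and the rounded ends of the stays of length at least $L_1$. Each letter has $O(\ell/L_1)$ of them, so there are $e^{o(\ell)}$ classes. The recorded stays, joined across junctions, form $\mathcal I$.
\end{proof}

A \emph{cut} is a junction at a time $t\in[5T,(H-5)T]$. There is one within $o(T)$ of any such time. It splits each word as $w'w''$. Put
\[
\cX_t=\{\gamma_{w''}^+\},\qquad \cY_t=\{\gamma_{w'}^-\}.
\]
These sets are at distance $\gtrsim1$ from each other and within $h^2$ of $\Lambda$. Every geodesic from $\cY_t$ to $\cX_t$ follows the itinerary $\mathcal I$, with time measured from the cut. Let a superscript $\e$ denote the Euclidean $h^{1-\e}$-neighbourhood. Then
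\begin{equation}\label{one}
\|\1_{\cX_t^\e}J^*\1_{\cY_t^\e}\|\ga1 .
\end{equation}
Indeed, $g=\cL_{W'}f$ equals $J^*\1_{\cY_t^\e}Jg$ up to a negligible error, by Lemma \ref{basic}(b). Multiplying $g$ by a smooth cutoff to the Euclidean $h$-neighbourhood of $\cX_t$ keeps it slow and does not change $\cL_{W''}g$. Now use Lemma \ref{basic}(a). In the same way, if $W_0$ is the part of $W$ between two cuts $t<t'$, then
\begin{equation}\label{two}
\|\1_{\cX_{t'}^\e}\,\cL_{W_0}J^*\1_{\cY_t^\e}\|\ga1 .
\end{equation}
From now on we only consider intervals meeting $\cT_0=[10T,(H-10)T]$.

\section{Long stays}\label{S4}

\begin{Lemma}\label{slab}
Let $\e>0$, let $k,b,\rho,\rho'$ lie between fixed powers of $h$, and assume $b\la1$ and $k\le h^\e\rho$. Let $B$ have kernel $k^{-D/2}e^{i\Phi/k}a$, with $a$ bounded in $C_c^\infty$. Suppose that, up to constants and errors $O(bh^\e)$ in $C^\infty$,
\[
\Phi=x\cdot y,\qquad F(x)=\xi\cdot x,\qquad F'(y)=\eta\cdot y,
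\]
where $|\xi|,|\eta|\la1$ and $|\xi\cdot\eta|\gtrsim b$. Then $\|\1_{|F|\le\rho}B\1_{|F'|\le\rho'}\|^2\la\rho\rho'/kb$.
\end{Lemma}
\begin{proof}
Take a Schwartz function $\chi\ge\1_{[-1,1]}$ with $\hat\chi$ compactly supported. The squared norm is at most a constant times
\[
\int|\hat\chi(\theta)|\,\big\|\1_{|F|\le\rho}Be^{i\theta F'/\rho'}B^*\1_{|F|\le\rho}\big\|\,d\theta .
\]
Put $s=\theta k/\rho'$ and $\mu=|x-x'|+|s|$. The kernel at $(x,x')$ is an integral in $y$. The gradient of its phase is $k^{-1}(\zeta+O(\mu bh^\e))$, where $\zeta=x-x'+s\eta$. Also $|\xi\cdot(x-x')|\le2\rho+O(\mu bh^\e)$.

Suppose $|s|b\ge C\rho$. Then $|\zeta|\ga\mu b$. This is clear if $|x-x'|\ge(2|\eta|+1)|s|$, and otherwise it follows from $|\xi\cdot\zeta|\gtrsim|s|b$. Since $k\le h^\e\rho$, the kernel is negligible. The remaining $\theta$ satisfy $|\theta|\lesssim\rho\rho'/kb$, and $B$ is bounded.
\end{proof}

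\begin{Prop}\label{long}
\begin{enumerate}
\item[(a)] Every interval of $\mathcal I$ has length at most $2T+o(T)$.
\item[(b)] For each $\delta>0$ there is $\delta'>0$ such that the following holds for small $h$. If two full intervals $[a_1,b_1]$, $[a_2,b_2]$ have midpoints with $m_2-m_1\ge(1+\delta)T$, then $a_2-b_1\ge\delta'T$.
\end{enumerate}
\end{Prop}
\begin{proof}
In both parts we contradict \eqref{one}. We localize $x$ and $y$ to Euclidean balls of radii $s$ and $s'$ by Lemma \ref{loc}, pass to paired charts, and rescale the balls to unit size. By \eqref{P} we obtain an operator as in Lemma \ref{slab}, with $k\asymp h/ss'$ and $\Phi=x\cdot y+O(ss')$. In the original units, the bound of that lemma reads $\rho\rho'/hb$.

(a) Otherwise cut in the middle of a subinterval of length $(2+4\delta)T$, with $\delta$ small. Both $\cX$ and $\cY$ lie within $\rho=h^{1/2+\delta-o(1)}$ of the same sheet. Take $s=s'=h^{1/4}$, with centres on the sheet. In both charts the sheet is the same proper linear subspace. Let $\xi=\eta$ be normal to it, and $b=1$. The squared norm is then $\la h^{2\delta}$.

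(b) Otherwise $a_2\le b_1+o(T)$. Cut at $a_2+o(T)$ and measure time from there. By (a), $b_1\le T+o(T)$. Only $\la1$ members of $\mathcal S$ come within $o(T)$ of $o$, so we may fix the two sheets. In paired charts at $(x_0,y_0)\in\cX\times\cY$, they lie in translates $(v_0,z_0)\Sigma_R$ and $(v_0',z_0')\Sigma_{R'}$, with $R\asymp e^{-a_2}$ and $R'\asymp e^{b_1}$. Put
\[
b=1/RR',\quad s=h^\e/R',\quad s'=h^\e/R,\quad \rho=h^{-3\e}e^{-b_2},\quad \rho'=h^{-3\e}e^{a_1}.
\]
By (a), the thickenings in Lemma \ref{loc} are smaller than $\rho$ and $\rho'$. This also gives the hypothesis on $k$.

Fix a unit vector $\zeta\in\mathfrak z$. By \eqref{full}, the functions
\[
F_0=\frac{|v-v_0|^2-R^2}{2R},\qquad F_1=\frac{\langle\zeta,\,z-z_0-\frac12[v_0,v]\rangle}R
\]
are $O(\rho)$ on the thickened $\cX$. After rescaling they are affine up to $O(s/R)=O(bh^\e)$. Define $F_0',F_1'$ likewise, and put $c=\langle v_0,v_0'\rangle/RR'$. For the pair $F_0,F_0'$ we have $\xi\cdot\eta=c$. For $F_1,F_1'$ we have $\xi\cdot\eta=c/4+b/2$, because $J_\zeta$ is orthogonal. One of these has modulus at least $b/4$. So the squared norm is
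\[
\la\frac{\rho\rho'}{hb}\asymp h^{-6\e}e^{2T-2(m_2-m_1)}\le h^{\delta-6\e}.\qedhere
\]
\end{proof}

\section{The vertical directions}\label{S5}

We use four sets of times:
\begin{itemize}
\item $\sA$ is the union of the first halves of the full intervals;
\item $\sB$ is the union of their second halves;
\item $\sP$ is the set of times in no interval of $\mathcal I$;
\item $\sN$ is the union of $\sP$ and the thin intervals.
\end{itemize}
Every time lies in $\sA\cup\sB\cup\sN$. The words \emph{porous} and \emph{curved}, and the Fourier transform $\cF_m$, are defined in Appendix \ref{App}.

Fix $0<\eta\le1/20$ and a cut, taken as time $0$. Let $\tau_1,\tau_2\ge4\eta T$ satisfy $\tau_1+\tau_2=(1-\eta)T$, and put $m=2\eta T$. To a time $t$ in the \emph{window} $[\tau_1,\tau_1+\eta T]$ we attach the scale $s(t)=2(t-\tau_1)$.

\begin{Lemma}\label{vert}
For each $\e>0$ there are $\nu>0$ and bounded sets $E,F\subset\R^q$ with $\|\1_E\cF_m\1_F\|\ga1$ and the following properties. At each point of $E$, apart from a set of times $t$ of measure $O(\e T)$:
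\begin{enumerate}
\item[(a)] $E$ is $\nu$-porous on lines at scale $s(t)$ if $t\in\sP$, or if $t$ is in the first half of a full interval beginning after time $3\eta T$;
\item[(b)] $E$ is $\nu$-porous at scale $s(t)$ if $t\in\sN$.
\end{enumerate}
The same holds for $F$ at scale $m-s(t)$, with the time $t-T$ and the direction of time reversed. Moreover:
\begin{enumerate}
\item[(c)] if $[a,b]$ is a thin interval with $a$ in the window, $E$ is curved on $[s(a),s(a)+l]$, provided $l\le\kappa\min(b-a,2\tau_1-a)$ and $s(a)+l\le m-2\e T$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Apply Lemma \ref{loc} to \eqref{one}, with Euclidean balls of radii $e^{-2\tau_1}$ and $e^{-2\tau_2}$ centred at $x_0\in\cX$ and $y_0\in\cY$. The product of the radii is $he^m$, and $he^{2m}\le1$. So by \eqref{P}, the rescaled operator is a Fourier transform with parameter $\asymp e^m$ and a smooth amplitude. Remove the amplitude by a Fourier series, and enlarge the sets to products $\mathfrak v\times E$ and $\mathfrak v\times F$. Here $E$ is the $O(h^{-\e}e^{-m})$-neighbourhood of
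\[
\{e^{2\tau_1}z:\ (v,z)\in\cX,\ |v|+|z|\lesssim e^{-2\tau_1}\},
\]
and $F$ is defined in the same way. This gives the norm bound. The thickening only affects the last $O(\e T)$ scales.

For $(v,z)$ as above, the point $(0,z)$ is within $O(e^{-2\tau_1})$ of $(v,z)$. This is much less than $e^{-t}$ throughout the window. For $t\in\sP$, Proposition \ref{itin}(b) and Lemma \ref{holes}(a) therefore give porosity on lines. For $t$ in a thin interval, Lemma \ref{holes}(b) gives porosity, except within $O(1)$ of its ends. Lemma \ref{thin}, rescaled by $\delta_{e^a}$, gives (c).

Finally let $[a,b]$ be full, with $a\ge3\eta T$. By \eqref{full}, the values of $z$ in a Euclidean ball of radius $e^{-2a}$ lie in $O(1)$ Euclidean balls of radius $Ce^{-a}\max(e^{-b},e^{-2\tau_1})$. This radius is a small multiple of $e^{-2t}$ for $a+C'\le t\le(a+b)/2-C'$. That gives porosity on lines.
\end{proof}

\begin{Lemma}\label{pair}
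Within $\cT_0$, the following sets have measure $o(T)$:
\[
\{t\in\sB\cup\sP:\ t+T\in\sA\cup\sN\},\qquad \{t\in\sB\cup\sN:\ t+T\in\sA\cup\sP\}.
\]
\end{Lemma}
\begin{proof}
The two claims are symmetric. Suppose the first set has measure $\gtrsim T$. For $t$ in it, let $b(t)$ be the end of a full interval with $t$ in its second half, or $b(t)=t$ if $t\in\sP$. Let $a(t)=t+T$ if $t+T\in\sN$. Otherwise let $a(t)$ be the beginning of a full interval with $t+T$ in its first half.

There are boundedly many intervals of length at least $T/2$. Discard the $t$ for which $t$ or $t+T$ is within $\delta T$ of one of their midpoints. For small $\delta$ a set of measure $\gtrsim T$ remains, and on it $a(t)-b(t)\ge\delta'T$ for some $0<\delta'<1$. This is clear if the intervals involved are shorter than $T/2$. Otherwise it follows from Proposition \ref{long}(a) if one interval is involved, and from \ref{long}(b) if two are.

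Take $\eta=\delta'/20$. By the pigeonhole principle, there are a cut and a window such that, for a set of $t$ of measure $\gtrsim T$, the time $t+T$ is in the window and the cut is in $[b(t)+5\eta T,a(t)-5\eta T]$. This set may be taken to be a union of $o(T)$ intervals. Apply Lemma \ref{vert} with small $\e$. At nearly all the corresponding scales, $E$ is porous and $F$ is porous on lines. This contradicts Proposition \ref{porous}.
\end{proof}

\begin{Prop}\label{period}
Within $\cT_0$, for small $h$ and with $C$ independent of $H$,
\[
|\sN|+|\sA\cap\sB|+|\sB\triangle(\sB+T)|\le CT .
\]
\end{Prop}
\begin{proof}
By Lemma \ref{pair}, up to measure $O(T)$,
\[
(\sB\cup\sP)+T\subset\sB\setminus(\sA\cup\sN),\qquad (\sA\cup\sP)-T\subset\sA\setminus(\sB\cup\sN).
\]
Compare the measures of the two sides. Up to measure $O(T)$, the set $\sP$ is empty, the sets $\sA,\sB,\sN$ are disjoint, and each of them is invariant under translation by $T$.

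It remains to bound the union of the thin intervals. Choose a disjoint subfamily with at least a third of its measure, and keep the initial fraction $\kappa/100$ of each member. Suppose these segments have total length greater than $C'T$, with $C'$ large. The set $\{t\in\sN:t-T\notin\sN\}$ has measure $O(T)$. So segments of total length at least $C'T/2$ meet it in a proportion at most $\e_0/2$, where $\e_0$ is the constant of the appendix.

Take $\eta=1/20$ and $\tau_1=\tau_2$. Some window contains such segments, of total length $\gtrsim T$, away from its end. By Lemma \ref{vert}, $E$ is curved on them and $F$ is porous at nearly all the dual scales. This contradicts Proposition \ref{curved}.
\end{proof}

\section{The horizontal directions and the proof of the theorems}\label{S6}

\subsection{Case of $\mathrm{Spin}(n,1)$}
There are no full sheets, so $\sN\supset\cT_0$. For large $H$ this contradicts Proposition \ref{period}.

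\subsection{Cases of $\mathrm{SU}(n,1)$, $\mathrm{Sp}(n,1)$ and $\mathrm F_4$}
Some interval $\cT_1\subset\cT_0$ of length $\sqrt H\,T$ meets the three sets of Proposition \ref{period} in measure $O(T/\sqrt H)$. Let $H\to\infty$ by a diagonal argument, so that this measure is $o(T)$. We keep Propositions \ref{itin}(a) and \ref{long}(a), and \eqref{two} with $\e=o(1)$. We work at distance at least $10T$ from the ends of $\cT_1$.

\begin{Lemma}\label{cuts}
There is a family of full intervals covering all times but $o(T)$, with total overlap $o(T)$. There are cuts $t_1$ and $t_2=t_1+T+o(T)$ such that any member containing $t_1$ or $t_2$ has an end within $o(T)$ of it.
\end{Lemma}
\begin{proof}
Take a minimal subcover of the full intervals, so that only consecutive members $I,I'$ can meet. The second half of $I$ meets the first half of $I'$ in length at least $\frac12\min(|I\cap I'|,|I\triangle I'|)$. These lengths add up to $o(T)$. Whenever $|I\triangle I'|<|I\cap I'|$, delete the shorter of the two. The remaining intervals form the required family.

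Let $\phi(t)=\sum_I\dist(t,\R\setminus I)$, summed over this family. Then $\phi'=1-2\cdot\1_\sB$ up to $o(T)$ in $L^1$. So $\phi(t+T)-\phi(t)$ is constant up to $o(T)$. Since $0\le\phi\lesssim T$ and $|\cT_1|/T\to\infty$, the constant is $o(T)$. Take $t_1$ within $o(T)$ of an end of a member. Then $\phi(t_1)=o(T)$, hence $\phi(t_1+T)=o(T)$.
\end{proof}

Call a bounded set $E\subset N$ a \emph{comb} if there are $o(T)$ disjoint intervals $[a_i,b_i]\subset[-o(T),T]$, of total length $T-o(T)$, with the following property. In each ball of radius $e^{-a_i}$, the set $E$ lies within $O(e^{-b_i})$ of $O(1)$ translates of sets $\Sigma_R$ with $R\asymp e^{-a_i}$. A neighbourhood of size $\la e^{-T}$ of a comb is again a comb.

Put $\cX=\cX_{t_2}$ and $\cY=\cY_{t_1}$, and let $W_0$ be the part of $W$ between the cuts. Make the intervals of Lemma \ref{cuts} disjoint by trimming their far ends. We find that the following are combs, uniformly:
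\begin{itemize}
\item $\cX$ with $\gamma_w^-$ at infinity, and $\cY$ with $\gamma_w^+$ at infinity, for each $w\in W_0$;
\item $\{\gamma_w^-:w\in W_0\}$ with a point of $\cX$ at infinity;
\item $\{\gamma_w^+:w\in W_0\}$ with a point of $\cY$ at infinity.
\end{itemize}
Below, $\cX$ and $\cY$ also stand for their neighbourhoods of size $\la e^{-T}$. These contain the neighbourhoods in \eqref{two}.

\begin{Lemma}\label{comb}
Let $E$ be a comb.
\begin{enumerate}
\item[(a)] The part of $E$ above a ball of radius $e^{-T}$ in $\mathfrak v$ is covered by $\la e^{qT}$ balls of radius $e^{-T}$.
\item[(b)] $E$ is a disjoint union of $\la e^{qT}$ pieces. The vertical fibres of each piece have measure $\la e^{-2qT}$, and its projection to $\mathfrak v$ is curved on every $[a_i,b_i]$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $t$ run in increasing order through the $a_i$, the $b_i$ and $T$. Partition $E$ successively into cells of diameter $O(e^{-t})$, each lying above one dyadic cube of $\mathfrak v$ of side $\asymp e^{-t}$.

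Consider the step from $a_i$ to $b_i$. Translate a cube of side $\asymp e^{-b_i}$ to the origin. By \eqref{full}, the part of a given cell above this cube has its $z$-coordinate in $O(1)$ Euclidean balls of radius $O(e^{-a_i-b_i})$. So the cell needs only $O(e^{q(b_i-a_i)})$ children above each cube. A step across a gap of length $g$ needs $O(e^{2qg})$. The product of these numbers is $\la e^{qT}$, which proves (a).

Give distinct colours to the children of a cell that lie above the same cube. Define a piece by fixing the sequence of colours. At each level, a piece has at most one cell above each cube. At the last level this bounds the fibres. At level $a_i$ it shows, by \eqref{full}, that the projection is curved.
\end{proof}

\begin{Lemma}\label{word}
There is $c>0$ such that $\|\1_\cX\cL_wJ^*\1_\cY\|\la e^{-(q+c)T}$ for all $w\in W_0$.
\end{Lemma}
\begin{proof}
Use charts $x=(v,z)$ with $\gamma_w^-=\infty$ and $y=(v',z')$ with $\gamma_w^+=\infty$. Put $r=e^{-|\gamma_w|}=e^{-T+o(T)}$. By \eqref{P}, $\log P(\delta_rx,y)=r\langle v,v'\rangle+O(r^2)$, and $r^2\la h$. Also $h^{-D/2}r^{Q/2}=e^{pT/2+o(T)}$. So the kernel of $\cL_wJ^*$ is
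\begin{equation}\label{kernel}
d(x,\gamma_w^-)^{-2i/h}\,d(y,\gamma_w^+)^{-2i/h}\ e^{pT/2}\exp\Big(-\frac{ir}{2h}\langle v,v'\rangle\Big)\,a(x,y),
\end{equation}
where all derivatives of $a$ are $\la1$. Drop the first two factors, and remove $a$ by a Fourier series. What is left integrates in $z'$, applies $\cF_m$ on $\mathfrak v$ with $m=T+o(T)$, and is constant in $z$.

Take one piece of $\cX$ and one of $\cY$, as in Lemma \ref{comb}(b), with projections $E$ and $F$. By Cauchy--Schwarz on the fibres, the norm between the pieces is $\la e^{-2qT}\|\1_E\cF_m\1_F\|$. Both projections are curved on intervals of total length $T-o(T)$. In particular $F$ is porous, with a fixed constant, at all but $o(T)$ scales. After a rescaling by $e^{o(T)}$, Proposition \ref{curved} gives $\|\1_E\cF_m\1_F\|\le e^{-cT}$. Finally, a block matrix with $\la e^{qT}$ rows and columns has norm $\la e^{qT}$ times that of its largest block.
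\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T1}]
Put $F_w=\cL_wJ^*\1_\cY g$, with $\|g\|=1$. Take a ball of radius $e^{-T}$ centred at $x_0\in\cX$, and dilate it to unit size. By \eqref{kernel}, $F_w$ becomes $\exp(ie^T\langle\xi_w,v\rangle)$ times a function of polynomial size, each derivative of which costs $\la1$. Here $\xi_w$ is the horizontal gradient of $-2\log d(\cdot,\gamma_w^-)$ at $x_0$. So, after a smooth cutoff to the ball, $\langle F_w,F_{w'}\rangle$ is negligible unless $|\xi_w-\xi_{w'}|\la e^{-T}$.

By \eqref{P}, $\xi_w$ is an invertible affine function of the $\mathfrak v$-coordinate of $\gamma_w^-$ in a chart with $x_0=\infty$. By Lemma \ref{comb}(a), each $w$ therefore interacts with $\la e^{qT}$ words $w'$. Summing over the balls, and slightly enlarging $\cX$ on the right, we get
\[
\Big\|\1_\cX\sum_wF_w\Big\|^2\la e^{qT}\sum_w\|\1_\cX F_w\|^2+O(h^\infty).
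\]
Let $B_w=\1_\cX\cL_wJ^*\1_\cY$. The same argument in the variable $y$, followed by Lemma \ref{word}, gives
\[
\Big\|\sum_wB_w^*g_w\Big\|^2\la e^{qT}e^{-2(q+c)T}\sum_w\|g_w\|^2
\]
for arbitrary $g_w$. By duality, $\sum_w\|\1_\cX F_w\|^2\la e^{qT-2(q+c)T}$. Hence
\[
\|\1_\cX\cL_{W_0}J^*\1_\cY\|\la e^{-cT},
\]
which contradicts \eqref{two}.
\end{proof}

\subsection{The resolvent}
\begin{proof}[Proof of Theorem \ref{T2}]
We use two results of \cite{BO}. First, the extension map, and with it the Eisenstein series, is meromorphic in $\lambda$. Its leading Laurent coefficient at a non-real pole takes values in resonant states. Second, for compactly supported $f$ and $g$, the Plancherel theorem writes $\langle(\Delta-z)^{-1}f,g\rangle$ as a finite sum of eigenvalue terms and of integrals
\[
\int_0^\infty\frac{e_\sigma(\zeta)\,p_\sigma(\zeta)}{\zeta^2+c_\sigma-z}\,d\zeta,\qquad\sigma\subset\tau|_M .
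\]
Here $e_\sigma$ pairs the Eisenstein transforms of $f$ and $g$ at $\pm i\zeta$, and $p_\sigma$ is the Plancherel density. The poles of $p_\sigma$ are imaginary; see \cite{Roby}. By Theorem \ref{T1}, $e_\sigma$ is holomorphic for $|\Im\zeta|<\beta$ and $\Re\zeta$ large. Deforming the contour near $\sqrt{z-c_\sigma}$ gives the continuation.
\end{proof}

\appendix
\section{The uncertainty principles}\label{App}

Let $\cF_m$ be the unitary operator on $L^2(\R^n)$ with kernel proportional to $\exp(-ie^m\langle x,y\rangle)$. Let $E\subset\R^n$ and $x\in E$.
\begin{itemize}
\item $E$ is \emph{$\nu$-porous} at $x$ and scale $s$ if some point within $e^{-s}/\nu$ of $x$ has distance at least $\nu e^{-s}$ from $E$.
\item It is \emph{$\nu$-porous on lines} there if every line through $x$ contains such a point.
\item $E$ is \emph{curved} on $[s,s+l]$ if, in each ball of radius $e^{-s}$, it lies within $O(e^{-s-l})$ of $O(1)$ hyperspheres of radius $\asymp e^{-s}$.
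\end{itemize}

In the next two statements $m\to\infty$, the sets $E,F$ are bounded, and $\cT\subset[0,m]$ is a disjoint union of $o(m)$ intervals with $|\cT|\ge\theta m$. The constant $\e_0>0$ depends only on $n$. The constant $c>0$ depends on $n,\nu,\theta$ and the implied constants.

\begin{Prop}\label{porous}
Suppose that at each of its points $E$ is $\nu$-porous at scale $s$, for all $s\in\cT$ outside a set of measure $\e_0|\cT|$ that may depend on the point. Suppose that, in the same sense, $F$ is $\nu$-porous on lines at scale $m-s$. Then $\|\1_E\cF_m\1_F\|\le e^{-cm}$.
\end{Prop}

\begin{Prop}\label{curved}
Suppose that $E$ is curved on each interval of $\cT$, and that $F$ is $\nu$-porous at scale $m-s$ in the sense above. Then $\|\1_E\cF_m\1_F\|\le e^{-cm}$.
\end{Prop}

Proposition \ref{porous} extends Cohen's theorem \cite{Co} by allowing exceptional scales that depend on the point. Badalucco and Franchi \cite{BF} observed that the underlying unique continuation needs only a few scales. Changing $\nu$ by a constant, we may count integer scales.

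\subsection{Separation of scales}

\begin{Lemma}\label{loc}
Let $B$ have kernel $h^{-n/2}e^{i\Phi/h}a$, with $a\in C_c^\infty$ and $\det\partial_x\partial_y\Phi\neq0$. Let $ss'\ge h^{1-\e}$. Then
\[
\|\1_EB\1_F\|\lesssim\sup_{I,I'}\|\1_{E^+\cap I}B\1_{F^+\cap I'}\|+O(h^\infty),
\]
where $I,I'$ are balls of radii $O(s),O(s')$, and $E^+,F^+$ are the neighbourhoods of sizes $h^{1-\e}/s'$ and $h^{1-\e}/s$. The same holds for the Fourier transform with phase $\langle x,y\rangle/h$ on all of $\R^n$.
\end{Lemma}
\begin{proof}
Majorize $\1_E$ by a cutoff $\chi$ that is smooth at scale $h^{1-\e}/s'$. For non-adjacent cubes $I'$ of side $s'$ in a small patch, the operators $\chi B\1_{I'}$ have orthogonal ranges up to $O(h^\infty)$, by integration by parts. Repeat with the adjoint. For the Fourier transform, take $\chi$ band-limited and rapidly decreasing away from $E$. The orthogonality is then exact.
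\end{proof}

Below $\mathsf D=-i\nabla$.

\begin{Lemma}\label{prod}
Let $a_j=a_j(x)$ and $b_j=b_j(\mathsf D)$ be finitely many bounded real functions, with $\supp\hat a_j\subset B(0,R_j)$. Suppose that $\delta_j=R_j\operatorname{Lip}(\sum_{i>j}b_i)\le1$. Then
\[
\|e^{\sum a_j}e^{\sum b_j}\|\le\prod_j\big(1+2\delta_je^{5\|a_j\|}\big)\|e^{a_j}e^{b_j}\|.
\]
\end{Lemma}
\begin{proof}
Put $a'=\sum_{j>1}a_j$ and $b'=\sum_{j>1}b_j$. The operator $a_1$ changes the value of $b'$ by at most $\delta_1$. So $\zeta\mapsto e^{-\zeta b'}a_1e^{\zeta b'}$ has exponential type at most $\delta_1$, and its norm is $\|a_1\|$ on $i\R$. By Bernstein's inequality, $e^{-b'}a_1e^{b'}=a_1+r$ with $\|r\|\le2\delta_1\|a_1\|$. Now
\[
e^{a_1+a'}e^{b_1+b'}=(e^{a'}e^{b'})(e^{a_1+r}e^{-a_1})(e^{a_1}e^{b_1}).
\]
Bound the middle factor by Duhamel's formula, and use induction.
\end{proof}

\subsection{Porous sets}
The next lemma is a form of the microlocal Holmgren theorem of H\"ormander and Kashiwara. The proof follows Sj\"ostrand's method \cite{Sj}.

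\begin{Lemma}\label{holm}
Let $f\in\mathcal S'(\R^n)$ vanish on a ball. Suppose that on each line through $0$ there are points $\xi_k\to\infty$ with $\dist(\xi_k,\supp\hat f)\gtrsim|\xi_k|$. Then $f=0$.
\end{Lemma}
\begin{proof}
Otherwise, after a translation and a dilation, $0\in\supp f$ and $f=0$ on $B(-\omega,1)$ for a unit vector $\omega$. Take the points $\xi_k$ on $\R\omega$, all on one side of $0$, and put $R=|\xi_k|$. Let $F_R(z)=\int f(x)e^{-R(x-z)^2/2}dx$ on $\mathbb C^n$. Let $U$ be the upper regularization of $\limsup R^{-1}\log|F_R|$. It is plurisubharmonic, and
\[
U(a+ib)\le\tfrac12|b|^2-\tfrac12\dist(a,\supp f)^2 .
\]
On the Fourier side we get $U(a+ib)\le\frac12|b|^2-c$ for $b$ near one of $\pm\omega$.

So the subharmonic function $w(\zeta)=U(\zeta\omega)+\frac12\Re(\zeta^2)$ is $\le0$ on the strip $-1\le\Re\zeta\le0$, and negative somewhere inside it. By Hopf's lemma, $w\le c\,\Re\zeta$ on a left half-disc at $0$. On the right half-disc, $w\le\frac12(\Re\zeta)^2$. Averaging over a small circle gives $U(0)<0$. By Hartogs' lemma, $F_R$ is exponentially small near $0$. Since $(R/2\pi)^{n/2}F_R\to f$, we get $0\notin\supp f$, a contradiction.
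\end{proof}

For closed sets $E,F$, call $x\in E$ \emph{good} if $E$ is $\nu$-porous at $x$ and scale $0$. Call $\xi\in F$ \emph{$k$-good} if, for each $i\le k$, the set $F$ is $\nu$-porous on lines at $\xi$ and some integer scale in $[-2^{i+1},-2^i]$. Put
\[
g_E=\max\big(0,1-\e\dist(\cdot,\text{good points})\big),\qquad p_E=\min\big(1,k\dist(\cdot,E)\big),
\]
and define $g_F,p_F$ likewise, with $k$-good points.

\begin{Lemma}\label{uc}
There is $k=k(n,\nu,\e)$ such that, for all $E$ and $F$,
\[
g_E(x)+g_F(\mathsf D)\le1+C_n\e+k\big(p_E(x)+p_F(\mathsf D)\big).
\]
\end{Lemma}
\begin{proof}
Let $V$ be the Gaussian wave packet transform, an isometry into $L^2(\R^{2n})$. Put $\mathcal G=\supp g_E\times\supp g_F$. Since $g_E$ and $g_F$ are $\e$-Lipschitz, the quadratic form on the left is at most $(1+C\e)\|f\|^2+\int_{\mathcal G}|Vf|^2$. With $f'=p_E^{1/2}f$ and $f''=p_F^{1/2}(\mathsf D)f$, it suffices to prove
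\[
\int_{\mathcal G}|Vf|^2\le\e\|f\|^2+k\|f'\|^2+k\|f''\|^2 .
\]
We use a compactness argument in the manner of Schnol. Suppose the inequality fails for every $k$. Let $\omega$ be the probability density proportional to $(1+|z|)^{-2n-1}$. At some point of $\mathcal G$,
\[
|Vf|^2>\omega*\big(\e|Vf|^2+k|Vf'|^2+k|Vf''|^2\big).
\]
Move this point to the origin, and normalize $|Vf(0)|=1$. Along a subsequence, $f$ converges in $\mathcal S'$ to some $f_\infty\ne0$, while $f',f''\to0$. The sets $E,F$ converge locally, and their limits contain the supports of $f_\infty$ and $\hat f_\infty$. There are good and $k$-good points within $1/\e$ of the origin. So $f_\infty$ satisfies the hypotheses of Lemma \ref{holm}, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{porous}]
Regard $y$ as the operator $\pm e^{-m}\mathsf D$. Fix a small $\e$ depending on $n$, and take $k$ from Lemma \ref{uc}. For each integer $s\in\cT$, apply that lemma to $e^sE$ and $e^{m-s}F$. In the rescaled variables put
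\[
a_s=\alpha(g_E-kp_E),\qquad b_s=\alpha(g_F-kp_F).
\]
Mollify $a_s$ so that it has bandwidth $O(e^s)$ in $x$, changing it by at most $\alpha\e$. If $\alpha$ is small in terms of $k$ and $\e$, expanding the exponentials gives $\|e^{a_s}e^{b_s}\|\le e^{\alpha(1+C\e)}$. Restrict $s$ to one residue class modulo a large constant $L$, with $N$ elements in $\cT$. Lemma \ref{prod} gives
\[
\|e^{\sum a_s}e^{\sum b_s}\|\le e^{\alpha(1+C\e)N}.
\]

If a point of $F$ is not $k$-good for $s$, then some $[s+2^i,s+2^{i+1}]$ with $i\le k$ contains only scales that are exceptional or outside $\cT$. By the Hardy--Littlewood maximal inequality, this happens for at most $C\e_0|\cT|+o(m)$ values of $s$. So, for small $\e_0$, each point of $E$ or $F$ is good for $90\%$ of the scales in more than half of the classes.

Split $E$ and $F$ into $2^L$ parts according to this set of classes. Any part of $E$ shares a class with any part of $F$. For that class, both $\sum a_s$ and $\sum b_s$ are at least $\alpha(0.9-\e)N$ on the respective parts. The norm between the parts is therefore at most $e^{-\alpha(0.8-C\e)N}$, and $N\gtrsim m$.
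\end{proof}

\subsection{Curved sets}
We use two known facts.

The first is the fractal restriction estimate of Du and Zhang \cite[Theorems 2.3 and 2.8]{DuZ}. Let $n/2<\alpha<n$. Let $F\subset B(0,R)$ satisfy $|F\cap B(y,r)|\le\gamma r^\alpha$ for all $y$ and $r$. Let $E$ be the $1/R$-neighbourhood of a hypersphere of radius $\asymp1$. Then
\begin{equation}\label{DZ}
\|\1_E\cF_0\1_F\|^2\lesssim_\e\gamma R^{\alpha/n-1+\e}.
\end{equation}
For $n=1$ this is the trivial volume bound.

The second is the volume bound for mean porous sets of Koskela and Rohde \cite{KR}. There is $0<\varkappa=\varkappa(n,\nu)<1/2$ with the following property. Suppose that at each point $F$ is $\nu$-porous at all but $b$ of the integer scales in $[-\log r,0]$. Then its $1$-neighbourhood meets each ball of radius $r$ in measure
\begin{equation}\label{KR}
\lesssim r^{n-\varkappa}e^{\varkappa b}.
\end{equation}
Indeed, each porous scale places the point in a fixed dilate of a Whitney cube of the complement, of the corresponding size. The number of such dilates containing a point is exponentially integrable.

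\begin{proof}[Proof of Proposition \ref{curved}]
Let the intervals be $[s_i,s_i+l_i]$, in increasing order. For each point of $F$, retain those in which the proportion of exceptional scales is at most $2\e_0$. Their total length is at least $|\cT|/2$. This splits $F$ into $2^{o(m)}$ parts, and we treat one part. We also drop the intervals shorter than a large constant, losing length $o(m)$.

Pass to the frequency variable, replacing $F$ by $e^mF$. For a small $c'$ put
\[
a_i=-\min\big(c'l_i,\ e^{s_i+l_i/2}\dist(x,E)\big),\qquad b_i=-\min\big(c'l_i,\ e^{-s_i}\dist(\xi,F)\big).
\]
Mollify $a_i$ to bandwidth $e^{s_i+l_i/2}$, which changes it by $O(1)$. In Lemma \ref{prod} we have $\delta_i\lesssim e^{-l_i/2}$. So the norm to be estimated is at most $\prod_iC\|e^{a_i}e^{b_i}\|$.

Put $R=e^{l_i/2}$. Up to $O(e^{-c'l_i})$ and a constant factor, $\|e^{a_i}e^{b_i}\|$ is bounded by the norm of the Fourier transform between the neighbourhoods of $E$ and $F$ of sizes $l_ie^{-s_i}/R$ and $l_ie^{s_i}$. Rescale by $e^{s_i}$ and apply Lemma \ref{loc} with $h=1/R$. At a cost $R^{C\e}$, we may restrict $x$ to a unit ball and $\xi$ to a ball of radius $R$, and take the two neighbourhoods of sizes $1/R$ and $1$.

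Now $E$ lies in $O(1)$ spherical shells. By \eqref{KR}, we can apply \eqref{DZ} with $\alpha=n-\varkappa$ and $\gamma\lesssim R^{4\varkappa\e_0}$. The squared norm is $\lesssim R^{4\varkappa\e_0-\varkappa/n+C\e}$. If $\e_0\le1/8n$ and $\e$ is small, this gives $C\|e^{a_i}e^{b_i}\|\le e^{-c''l_i}$. Taking the product over $i$ proves the proposition.
\end{proof}

\end{document}
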